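# Upper bounds on the Hausdorff dimension of real quadratic Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of a real quadratic polynomial has Hausdorff dimension less than two unless the polynomial is infinitely renormalizable. The bound is uniform over the non-renormalizable maps with only repelling cycles. We obtain the same conclusion for infinitely renormalizable maps whose periodic intervals shrink fast enough, in particular for all maps with large essential periods. The main step is a criterion that turns an area estimate into a dimension bound for arbitrary real combinatorics, including saddle-node cascades of unbounded length.

## 1. Introduction

The Julia set of a polynomial is nowhere dense, but its Hausdorff dimension can equal that of the plane. Let $J_c$ denote the Julia set of $p_c(z)=z^2+c$. Shishikura [Sh] proved that $\dim_H J_c=2$ for a generic $c$ on the boundary of the Mandelbrot set, and these generic parameters are non-renormalizable.

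It is an open question whether $\dim_H J_c=2$ can happen for real $c$, and whether $\sup_{c\in\mathbb R}\dim_H J_c<2$; see [DGT, DGM]. Levin and Zinsmeister [LZ] showed that the supremum exceeds $4/3$. Dudko, Gorbovickis and Tucker [DGT] raised this to $1.49781$.

The inequality $\dim_H J_c<2$ is known for hyperbolic and parabolic maps [Ur, Mc00], and under expansion hypotheses on the critical orbit ([GSm]; see also [RLS]). It is also known for certain infinitely renormalizable maps of bounded type [AL08] and, by a computer-assisted proof, for the Feigenbaum polynomial [DS]. These results do not reach maps with longer and longer saddle-node cascades. Such maps come close to parabolic maps at infinitely many scales, which is the mechanism behind Shishikura's theorem. We show that on the real line this mechanism cannot produce dimension two. Below, $\overline{\dim}_B\ge\dim_H$ is the upper box dimension.

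**Theorem 1.1.** *If $c\in\mathbb R$ and $p_c$ is not infinitely renormalizable, then $\dim_H J_c<2$. Moreover, for every $N\ge0$ there is $d_N<2$ such that $\overline{\dim}_B J_c\le d_N$ whenever $c\in[-2,1/4]$, all cycles of $p_c$ are repelling, and $p_c$ is at most $N$ times renormalizable.*

For $c\in[-2,1/4]$, let $P_0\supset P_1\supset\cdots$ be the finite or infinite sequence of central periodic intervals of $p_c$. We write $P_n=(-\beta_n,\beta_n)$, where one endpoint is periodic and $\beta_0$ is the larger fixed point. Theorem 1.1 is deduced from the following result.

**Theorem 1.2.** *There is an absolute constant $\Lambda>1$, and for every $B\ge1$ a number $d(B)<2$, with the following property. Suppose that $c\in[-2,1/4]$, all cycles of $p_c$ are repelling, and*
$$\beta_{n'}/\beta_n\le B\Lambda^{-(n'-n)}\quad\text{whenever } n\le n' \text{ and } P_{n'} \text{ exists.}\tag{1.1}$$
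*Then $\overline{\dim}_B J_c\le d(B)$.*

The essential period of a renormalization is, roughly, its period with the time spent deep inside saddle-node cascades left out; see [LY, §5]. By a theorem of Lyubich [Ly97], stated in this form in [LY, §5], the ratio $\beta_{n+1}/\beta_n$ tends to zero uniformly as the essential period grows. This gives:

**Corollary 1.3.** *There is an absolute constant $P$ such that $\dim_H J_c<2$ for every real infinitely renormalizable $p_c$ whose essential periods are eventually at least $P$. The bound is uniform over the maps all of whose essential periods are at least $P$.*

We do not settle the question for every real parameter. What remains are the infinitely renormalizable maps with long stretches on which $\beta_{n+1}/\beta_n$ is bounded below in geometric mean. Since $\Lambda$ is not computed, we make no claim about the ten maps of small period in [DGT]. For the remaining maps, Theorem 2.2 reduces the problem to estimates on area.

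The paper is organized as follows. Section 2 states this criterion and recalls the real bounds. Section 3 shows that real pullbacks are stable except near almost parabolic points. Section 4 proves the criterion, and Section 5 verifies its hypothesis and proves the theorems above. Distortion estimates are collected in the Appendix.

Several ideas come from earlier work. The principle that a "lean" critical point forces dimension below two is due to Avila and Lyubich [AL08], for periodic combinatorics. Inverse branches on half-planes were used to estimate area in [DS]. Following a backward orbit until it jumps away from the real line is a method of Lyubich and Yampolsky [LY]. The passage from Poincaré series to box dimension is Bishop's [Bi]. A uniform bound for the single saddle-node bifurcation at $c=1/4$ was obtained in [DSZ].

## 2. Upper bounds on the Hausdorff dimension

### 2.1. Conventions

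From now on $f=p_c$, where $c\in[-2,1/4]$ and **all cycles are repelling**. In particular, no iterate of $f$ maps a nondegenerate compact interval monotonically into itself.

We write $D_r(z)$ for a disc and $D_r=D_r(0)$. The constants $C$, and those implicit in $\lesssim$ and $\asymp$, do not depend on $c$. The hyperbolic length of an interval $I$ inside an interval $T$ is denoted by $\ell(I|T)$.

### 2.2. Poincaré series and lean maps

The critical orbit is real, so every inverse branch of $f^n$ is univalent on each half-plane. If $f^n(w)\notin\mathbb R$, define the *cost* of the orbit segment by
$$\chi_n(w)=\sum_{j<n}\log\frac{|f^j(w)|}{|\operatorname{Re}f^j(w)|}=\log\frac{|(f^n)'(w)|\,|\operatorname{Im}w|}{|\operatorname{Im}f^n(w)|}\ \ge 0 .$$
This is the logarithm of the expansion in the hyperbolic metric of $\mathbb C\setminus\mathbb R$. For $0<s\le1$ put $\phi_s(w)=|w|^{s-2}$ and
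$$G_s(z)=\sum_{n\ge0}\ \sum_{w\in f^{-n}(z)}|(f^n)'(w)|^{-2}\phi_s(w).$$
Thus $\int_XG_s$ is the $\phi_s$-weighted integral of the number of visits of an orbit to $X$. By Lemma A.2, if $z$ and $z'$ are at hyperbolic distance $d$ in a half-plane, then
$$|\operatorname{Im}z|^2G_s(z)\le e^{6d}\,|\operatorname{Im}z'|^2G_s(z').\tag{2.1}$$
The preimages of $D_1(4i)$ are pairwise disjoint and lie in $D_5$. Hence $G_s(4i)\lesssim1/s$, and $G_s$ is finite off $\mathbb R$.

**Definition 2.1.** Let $0<\sigma\le1/2$ and $M\ge1$. The map $f$ is *$(\sigma,M)$-lean* if $G_s(iy)\le My^{s-2}$ for $0<y\le1$ and $s\in\{\sigma,2\sigma\}$.

**Theorem 2.2.** *If $f$ is $(\sigma,M)$-lean, then there is $\delta=\delta(\sigma,M)>0$ such that*
$$\sum_{n\ge0}\ \sum_{w\in f^{-n}(4i)}|(f^n)'(w)|^{-2+\delta}<\infty .$$
*If in addition $J_c$ has zero area, then $\overline{\dim}_BJ_c\le2-\delta$.*

No assumption on the combinatorics is made here.

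### 2.3. The principal nest

An open interval $T$ symmetric about $0$ is *nice* if the orbit of $\partial T$ avoids $T$. If $0$ first returns to $T$ at time $q$, let $T'$ be the component of $f^{-q}(T)\cap\mathbb R$ containing $0$. If $0$ never returns, let $T'=\varnothing$. The interval $T'$ is nice, and it contains every pullback of $T$ of positive order that contains $0$. The return is *central* if $f^q(0)\in T'$.

Let $q_n$ be the period of $P_n$. Let $\alpha_n$ be the modulus of the orientation-reversing fixed point of $f^{q_n}$ in $P_n$, and put $A_n=(-\alpha_n,\alpha_n)$. In the period-doubling case $A_n=P_{n+1}$. Otherwise we have a *principal nest* $A_n\supset A_n'\supset A_n''\supset\cdots$, which terminates, or shrinks to $0$, or decreases to $\overline{P_{n+1}}$.

The *tops* of this nest are $A_n$ and the intervals $T'$ for which the return to $T$ is not central. A top $T$ with $T'\neq\varnothing$ starts a *cascade*
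$$T=T^0\supset T^1\supset\dots\supset T^m,\qquad T^{i+1}=(T^i)',\qquad T^i=(-t_i,t_i).$$
Here $F=f^q:T^1\to T$ is the central branch, and $m$ is the first index with $F(0)\notin T^m$. If $m<\infty$, then $T^m$ is the next top. If $m=\infty$, we put $t_m=\beta_{n+1}$. We have $F(z)=h(z^2)$, where $h^{-1}$ is a diffeomorphism on $T$. In describing such a map we assume that it has a minimum at $0$; the other case is symmetric.

We use three known results. The constant $\tau>0$ in them is absolute.

**(R1)** Write $f^{q_n}(z)=h(z^2)$ near $P_n$. Then $h^{-1}$ extends diffeomorphically over $(1+\tau)P_n$.

**(R2)** For every top $T$ we have $T'\subset(1-\tau)T$.

**(R3)** For every $\varepsilon>0$, at most $\varepsilon\log(r/r')+C(\varepsilon)$ tops of any one principal nest have radii in $[r',r]$.

These are the real bounds of Sullivan [MvS, Ch. VI], [LvS], the real bounds of Martens [Ma], [AL11, Appendix A], and the decay of geometry [Ly94, GSw, Ly97]. The last result says that $|T'|/|T|$ is exponentially small in $k$ at the $k$-th top, which gives (R3). Its constants are absolute for the following reason. In [Ly97, Theorems I and III] they depend, for real maps, only on the modulus of the quadratic-like renormalization, and these moduli have an absolute lower bound [LvS, LY]. (The complex nest of [Ly97] starts with a piece whose real trace lies between $A_n$ and $A_n'$. The two nests interlace, so the count in (R3) is unaffected.)

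## 3. Real pullbacks and gates

### 3.1. Consequences of the real bounds

**Lemma 3.1.** *There is an absolute $\tau'>0$ such that the following holds.*

*(a) Let $F=f^{q_n}$. On the interval $\tilde P=(1+\tau')P_n$ we have $|F'(y)|\asymp|y|/\beta_n$, and for $1\le l\le q_n$ we have $f^l(y)=h_l(y^2)$ with $h_l$ of bounded distortion. Moreover, $F^2(0)>0$ and $\alpha_n\asymp\beta_n$.*

*(b) Let $F$ be the central branch of a cascade with $m\ge2$, and let $\lambda=h'(0)$. For fixed $\eta>0$, we have $|F'(y)|\asymp\lambda|y|$ whenever $F(y)\in(1-\eta)T$. Moreover, $\lambda|F(0)|\gtrsim1$. If $F(0)>0$, then $F(y)>y$ on $T^1$. If $F(0)<0$, then $F$ vanishes in $(0,(1-\tau')t_m)$.*

*Proof.* (a) The distortion bounds follow from (R1), Lemma A.1 and the Koebe theorem. If $F(0)\ge0$ or $F^2(0)\le0$, then $F$ maps $[0,\beta_n]$ or $[F(0),0]$ monotonically into itself, which is impossible. Since $|F'(\alpha_n)|>1$, we get $\alpha_n\gtrsim\beta_n$.

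(b) By (R2), $F(0)\in(1-\tau)T$, so the first claim follows from the Koebe theorem. If $\lambda|F(0)|$ were small, $F$ would contract $[-2|F(0)|,2|F(0)|]$ into itself. If $F(0)>0$, the smallest positive fixed point of $F$ in $T^1$ would be non-repelling, so there is none.

Suppose that $F(0)<0$. Then $F(t_m)\in\overline{T^1}$ and $F(t_m)\ge|F(0)|$. Bounded distortion of $h^{-1}$ on $\overline{T^1}$ shows that the positive zero $\zeta$ of $F$ satisfies $t_m^2-\zeta^2\gtrsim\zeta^2$. ∎

A *critical pullback* of an open interval $O$, of time $k\ge1$, is an interval $W\ni c$ that $f^{k-1}$ maps diffeomorphically onto $O$. Its *reach* is $(\sup W-c)^{1/2}$. If $O$ lies in a nice interval $T$, the reach is at most the radius of $T'$.

Let $\mathcal R$ be the set of radii of all the $P_n$ and of all intervals in the principal nests.

**Lemma 3.2.** *(a) Every critical pullback of $(-R,R)$ has reach $\lesssim R$.*

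*(b) Let $T$ be nice, let $t$ and $t'$ be the radii of $T$ and $T'$, and let $t'\le R\le t/2$. Then every critical pullback $W$ of $(-R,R)$ has length at most $8t'^2$.*

*Proof.* (a) If $R\ge\beta_0$, the reach is at most $R$. Otherwise take the smallest radius in $\mathcal R$ that is at least $R$. If it is some $\beta_n$, the reach is at most $\beta_n\lesssim\alpha_n<R$. If not, the next interval of the nest has radius less than $R$.

(b) Let $i\ge0$ be minimal with $f^i(W)\subset(-R,R)$, and pull $T$ back along $W,\dots,f^i(W)$. A pullback containing $0$ would lie in $T'\subset(-R,R)$, contradicting minimality. So we obtain a critical pullback $\hat W\supset W$ of $T$, of reach at most $t'$. By Lemma A.1, $\ell(W|\hat W)\le\log9$, and the bound follows. ∎

### 3.2. Gates

The next lemma says that a critical pullback of a small interval around $x$ is definitely smaller than $|x|$. The only exception is a pullback that begins by passing through a saddle-node bottleneck.

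**Lemma 3.3.** *There are absolute constants $\eta\in(0,\tau)$ and $\rho_0>0$ such that for every small $\varepsilon>0$ there are $\rho=\rho(\varepsilon)\in(0,\varepsilon)$ and a set of nonzero real points, called gates, with the following properties. Each gate $v$ comes with an integer $q\ge1$ and a point $\xi\in D_{\varepsilon|v|}(v)$.*

*(i) The moduli of distinct gates differ by a factor of at least $1+\tau$.*

*(ii) We have $|f^j(v)|\ge|v|$ for $0\le j\le q$. On $D_{\rho_0|v|}(v)$ the map $F=f^q$ is univalent, does not vanish, and has an inverse branch $g$, increasing on $\mathbb R$, with*
$$|F(z)-z|\asymp|g(z)-z|\asymp|z-\xi|\,|z-\bar\xi|/|v| .$$
*The constants here do not depend on $\varepsilon$.*

*(iii) Let $x\ne0$ and $O=(x-\rho|x|,x+\rho|x|)$. Let $W$ be a critical pullback of $O$, of time $k$ and reach at least $(1-\eta)|x|$. Then there is a gate $v$ with $|x-v|\le\varepsilon|v|$, $k>q$ and $f^{k-q-1}(W)=g(O)$.*

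*Proof.* Take $\eta$ small compared with $\tau$ and $\tau'$. Given $W$ as in (iii), put $I=[0,(1-\eta)|x|)$ and $I_i=f^i(I)$. Then $f^k$ is monotone on $I$, and $I_k\subset O$. We take $\rho$ as small as each step requires. Since $O$ meets the critical orbit, $|x|\le(1+\eta)\beta_0$.

*Step 1: $|x|\notin[(1-\eta)\alpha_n,(1+\eta)\beta_n]$ for every $n$.* Suppose otherwise, and let $F=f^{q_n}$. We have $F^2(0)>0$ and $F^2(\alpha_n)=-\alpha_n$, and $F'$ is bounded. So $F^2$ vanishes in the interior of $I$, and therefore $k\le2q_n$.

Write $k=iq_n+l$ with $i\in\{0,1\}$ and $1\le l\le q_n$. The interval $F^i(I)\subset\tilde P$ has length $\gtrsim\beta_n$, and $f^l$ maps it into $O$. By Lemma 3.1(a), $|f^l(\tilde P)|\lesssim\rho\beta_n$. Hence $f^l$ maps $[x-\eta|x|,x+\eta|x|]\subset\tilde P$ monotonically into itself, a contradiction.

*Step 2: reduction to one cascade.* By Step 1, $|x|$ lies in the range of a principal nest. Let $T$ be its last top with $|x|<(1-\eta)t_0$, and use the notation of §2.3. Then
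$$I\supset[0,(1-\eta)^2t_m).\tag{3.1}$$
Since $I_k\subset T$ and $T$ is nice, each $I_i$ with $i<k$ is either disjoint from $T$ or contained in a domain of the first return map to $T$. Let $j\ge0$ be maximal such that the last $j$ visits to $T$ before time $k$ lie in $T^1$. Put $I^*=I_{k-jq}$, so that $F^j(I^*)\subset O$. We claim that
$$\text{either } I^*=I,\quad\text{or}\quad \ell(I^*|T)\ge\log2 .\tag{3.2}$$

Suppose that $I^*\ne I$. Then the visit preceding $I^*$ lies in a non-central return domain $L$. Pull $T$ back along $I_0,\dots,I^*$, obtaining intervals $T_i\supset I_i$.

If $i<k-jq$ and $0\in T_i$, then an iterate of $f$ maps $T_i$ into $L$. The critical orbit does not enter $L$ before time $mq$, and from that time on the orbit of $\partial T^m$ avoids $T$. Hence $m<\infty$ and $T_i\subset T^m$. This applies to $i=0$. If it also applied to some $i>0$, we would have $I\subset T_0\subset(T^m)'$, contrary to (R2) and (3.1).

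So $f(I)$ lies in a critical pullback of $T$ of time $k-jq$ and reach at most $t_m$. As $|f(I)|\ge t_m^2/2$, Lemma A.1 gives (3.2). In both cases of (3.2) we have $|I^*|\gtrsim|x|$, because $I^*\subset(1-\eta/2)T$.

*Step 3: $j\ge2$, $m\ge2$ and $F(0)>0$.* Suppose that $I^*=I$ and $j=1$. Apply the Koebe theorem to $h^{-1}$ on $T$. Since $F(I)\subset O$ and $\rho$ is small, $F$ maps $[-2|x|,2|x|]$ into $[x-\eta|x|/2,x+\eta|x|/2]$. The latter interval is then mapped monotonically into itself, which is impossible.

Suppose that $I^*\ne I$, and that $j\le1$ or $m=1$. When $T$ is pulled back from $I_k$ to $I^*$, at most one pullback of positive order contains $0$. Lemma A.1 gives $\ell(I^*|T)\lesssim\sqrt\rho$, contrary to (3.2).

Thus $j\ge2$. Also $m\ge2$, since in the case $I^*=I$ we have $F(0)\in F(I)\subset T^1$. Finally, if $F(0)<0$, then $F$ vanishes inside $I$ by Lemma 3.1(b) and (3.1). This contradicts the monotonicity of $f^k$, as $k\ge2q$.

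It follows that $x>0$ and $F(y)>y$ on $T^1$. Let $g$ be the increasing inverse branch of $F$. Then $I_{k-iq}=g^i(I_k)$ for $i<j$. In particular $f^{k-q-1}(W)=g(O)$.

*Step 4: an almost fixed point.* Fix a small $\varepsilon'>0$, take $\rho\ll\varepsilon'$, and let $O_0=(x-\varepsilon'x,x+\varepsilon'x)$. We claim that
$$F(y)-y\le2\varepsilon'x\quad\text{for some } y\in O_0\cap T^1.\tag{3.3}$$
Suppose not. Let $O_1,\dots,O_j$ be the successive pullbacks of $O_0$ by $F$ along the orbit of $I^*$. Then $g(\sup O_0)\le\inf O_0$, and by induction each $O_{i+1}$ lies to the left of $O_i$. If $F(0)\in O_i$, then $O_{i+1}$ lies to the left of $F(0)$ and has no further real preimage. So only $O_j$ can contain $0$. Lemma A.1 now gives $|I^*|\lesssim\sqrt{\rho/\varepsilon'}\,x$, a contradiction.

*Step 5: compactness.* Rescale so that $x=1$. By (3.3) and Lemma 3.1(b) we have $\lambda\lesssim1$. Then $F(0)\lesssim 1$ and $\lambda F(0)\gtrsim1$ give $\lambda\asymp F(0)\asymp1$. The maps $h^{-1}$ are univalent on $(\mathbb C\setminus\mathbb R)\cup(-1-\eta,1+\eta)$. They therefore form a normal family with univalent limits.

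Consider any limit $F_\infty$ as $\varepsilon'\to0$. It is holomorphic near $[0,1]$, has negative Schwarzian derivative away from $0$, and satisfies $F_\infty(y)\ge y$ and $F_\infty(1)=1$. Thus $F_\infty'(1)=1$. If $F_\infty''(1)=0$, then also $F_\infty'''(1)=0$, because $F_\infty(y)-y$ has a minimum at $1$. The Schwarzian would then vanish at $1$, so $F_\infty''(1)>0$. By the minimum principle for $F_\infty'$, there is no other fixed point in $[0,1]$.

Hence, for small $\varepsilon'$, the map $F$ has exactly two fixed points $\xi,\bar\xi$ in a disc of definite radius about $1$. They tend to $1$ as $\varepsilon'\to0$, and the estimates in (ii) hold. Put $v=\operatorname{Re}\xi\in T^1$. Its orbit stays outside $T$ until time $q$, and $F(v)>v$. This proves (ii) and (iii).

All points $x$ that lead to the same top are comparable to $F(0)$. Since $F_\infty$ has only one fixed point in $[0,1]$, they give the same $v$. Finally, $v>F(0)\ge t_m$, while the gates of later tops lie in $(1-\tau)T^m$. This proves (i). ∎

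## 4. Poincaré series over excursions

In this section we prove Theorem 2.2. Constants may depend on $\sigma$, and we write $\phi=\phi_\sigma$.

Fix $\varepsilon$ much smaller than $\eta$ and $\rho_0$, and let $\rho$ be given by Lemma 3.3. Put
$$\Sigma=\{z\neq0:\ |\operatorname{Im}z|\ge\rho|z|/20\}.$$
An *excursion* from $z\in\Sigma$ is a backward orbit $\gamma=(z_0,\dots,z_n)$, with $z_0=z$, $f(z_{i+1})=z_i$ and $n\ge1$, such that $z_1,\dots,z_{n-1}\notin\Sigma$. The last point is arbitrary. Its cost and its weight are
$$\chi(\gamma)=\chi_n(z_n),\qquad\mu(\gamma)=|(f^n)'(z_n)|^{-2}\phi(z_n).$$

### 4.1. The structure of an excursion

An excursion pays a bounded cost each time it comes closer to $0$ by a definite factor. It can pay more by spiralling towards the fixed point $\xi$ of a gate, but this happens at most once.

**Lemma 4.1.** *Every excursion contains points $w_1,\dots,w_\nu$, with $\nu\ge0$, occurring in this order among $z_1,\dots,z_{n-1}$, such that the following holds for some $\chi'\ge0$. We put $w_{\nu+1}=z_n$.*

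*(a) If $\nu\geq1$, then $|w_1|\lesssim|z|$, and $|w_{l+1}|\le(1-\eta/4)|w_l|$ for $l<\nu$.*

*(b) $\chi(\gamma)\le\chi'+C(\nu+1)+\log(|z_n|/|\operatorname{Re}z_n|)$.*

*(c) Let $1\le l\le\nu$ and $\Delta_l=1+|w_l/w_{l+1}|^2$. If $s\Delta_l\le1/C$, the inverse branch taking $w_l$ to $w_{l+1}$ is univalent on $D_{s|w_l|}(w_l)$ and maps it into $D_{Cs\Delta_l|w_{l+1}|}(w_{l+1})$.*

*(d) Either $\chi'=0$, or $\chi'$ is the cost of the segment from $z$ to $w_1$ and there is a gate $v$ with $|v|\lesssim|z|$, $|w_1|\asymp|v|$ and $\operatorname{dist}(w_1,\{\xi,\bar\xi\})\lesssim e^{-\chi'/2}|v|$.*

*Proof.* Let $N_v=D_{3\varepsilon|v|}(v)$. We use three terms for an index $1\le i<n$.

- It is *irregular* if some gate satisfies $|\operatorname{Re}z_i-v|\le\varepsilon|v|$, $i+q<n$ and $z_{i+q}=g(z_i)$. Otherwise it is *regular*.
- It is *early* if some gate satisfies $z_i\in N_v$ and $i\le q$.
- It is a *record* if $|z_l|>(1-\eta/4)|z_i|$ for $1\le l\le i$.

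If $i$ is irregular, then $z_i\in D_{2\varepsilon|v|}(v)$, and both $F(z_i)$ and $g(z_i)$ lie in $N_v$ by Lemma 3.3(ii).

Call a radius $R$ *admissible* if $\big|R-|v|\big|>5\varepsilon|v|$ for every gate $v$. We will use the following observation.

> $(*)$ If $R$ is admissible and $j<n$ is the first index $j\ge1$ with $|z_j|\le R$, then $j$ is a record, and it is regular or early.

Indeed, if $j$ is irregular, then admissibility gives $N_v\subset D_R$. If also $j>q$, then $z_{j-q}=F(z_j)\in D_R$, contrary to the choice of $j$.

*One step.* Let $i$ be a regular record and $x=\operatorname{Re}z_i$. Choose an admissible $R\in[(1-\eta/2)|z_i|,(1-\eta/4)|z_i|]$, which is possible by Lemma 3.3(i). Let $j$ be the first index $j\ge1$ with $|z_j|\le R$ or $j=n$. Then $j>i$.

Pull back the disc $U_i=D_{\rho|x|}(x)$, which contains $z_i$ in its concentric quarter. Suppose that the pullback $U_{l-1}$ is univalent and symmetric about $\mathbb R$, where $i<l\le j$. By Lemma A.1 it lies in the disc with diameter $W=U_{l-1}\cap\mathbb R$. There are three cases.

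- If $W$ lies to the right of $c$, then $U_l$ is again univalent and symmetric.
- If $W$ lies to the left of $c$, then $U_l$ is univalent and $\operatorname{Re}z_l^2<0$. So $z_l\in\Sigma$ and $l=n$.
- If $c\in W$, then the reach of $W$ is less than $(1-\eta)|x|$, by Lemma 3.3(iii) and the regularity of $i$. So $\operatorname{Re}z_l^2<(1-\eta)^2x^2$. Either $l=n$, or $z_l\notin\Sigma$ and hence $|z_l|\le R$. In both cases $l=j$.

Thus the branch from $z_i$ to $z_{j-1}$ is real and univalent on $U_i$. By Lemma A.2 its cost is bounded. If $j<n$, the last step also has bounded cost, because $z_j\notin\Sigma$.

Next we check (c) for the passage from $z_i$ to $z_j$. If $U_j$ is univalent, it omits $0$, and the Koebe theorem applies. Otherwise $U_{j-1}$ omits $c+x^2$. The branch to time $j-1$ then maps $D_{s|z_i|}(z_i)$ into the disc of radius $Cs(x^2+|z_j|^2)$ about $c+z_j^2$. Taking the square root gives (c).

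*The start, when there is no early index.* Choose an admissible $R\in[C_1|z|,2C_1|z|]$ with $C_1$ large, and define $j$ as above. Pull back $D_{2|z|}$ and repeat the argument, with Lemma 3.2(a) in place of Lemma 3.3. The cost up to $z_{j-1}$ is bounded. Put $\chi'=0$. If $j=n$, put $\nu=0$. Otherwise put $w_1=z_j$, whose index is a regular record by $(*)$.

*The start, when there is an early index.* Let $i$ be the last early index, with gate $v$. Let $l\ge0$ be maximal such that $i+lq<n$ and $z_{i+eq}=g^e(z_i)\in N_v$ for all $0\le e\le l$. Put $w_1=z_{i+lq}$, and let $\chi'$ be the cost from $z$ to $w_1$. The index of $w_1$ is regular, by maximality and Lemma 3.3(i).

For $0\le e\le q$, the map $f^e$ is real, univalent and nonvanishing on $D_{\rho_0|v|}(v)$. Hence $|f^e|\ge(1-C\varepsilon)|v|$ on $N_v$, with $C$ independent of $\varepsilon$. This shows that the index of $w_1$ is a record and that $|v|\lesssim|z|$.

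Since $z=f^i(z_i)\in\Sigma$, Lemma A.2 also shows that the cost from $z$ to $z_i$ is bounded and that $|\operatorname{Im}z_i|\asymp|v|$. So $z_i$ and $g(z_i)$ are at bounded hyperbolic distance in a half-plane, on which $g^l$ is univalent. Therefore
$$|g(w_1)-w_1|=|g^l(g(z_i))-g^l(z_i)|\lesssim|(g^l)'(z_i)|\,|v|\lesssim e^{-\chi'}|v| .$$
Together with Lemma 3.3(ii), this gives (d).

In both cases no index after that of $w_1$ is early. By $(*)$ we can therefore repeat the step, producing $w_2,w_3,\dots$, until we reach $z_n$. This proves (a)–(c). ∎

### 4.2. Exponential tails

**Proposition 4.2.** *Let $f$ be $(\sigma,M)$-lean, and let $z\in\Sigma$ with $|z|\le4$. For every $u\ge0$, the excursions from $z$ with $u\le\chi(\gamma)<u+1$ have total weight at most $CMe^{-u/C}\phi(z)$.*

*Proof.* By leanness and (2.1), for $s\in\{\sigma,2\sigma\}$ and non-real $w\in D_{10}$,
$$G_s(w)\lesssim M\,(|w|/|\operatorname{Im}w|)^{C}\phi_s(w).\tag{4.1}$$
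This settles bounded $u$, so assume that $u$ is large. Fix a small $b>0$. Put each excursion into the first of the following five classes that applies to it.

*1. $|z_n|\ge e^{bu}|z|$.* The total weight is at most $(e^{bu}|z|)^{-\sigma}G_{2\sigma}(z)\lesssim Me^{-\sigma bu}\phi(z)$.

*2. $|z_n|\le e^{-bu}|z|$.* Apply Lemma A.3 with $X=D_{Ce^{-bu}|z|}$. The total weight is $\lesssim ue^{-\sigma bu}\phi(z)$.

*3. $|\operatorname{Re}z_n|\le e^{-u/3}|z_n|$.* Apply Lemma A.3 with
$$X=\{w:\ |w|\le Ce^{bu}|z|,\ |\operatorname{Re}w|\le Ce^{-u/3}|w|\}.$$
The total weight is $\lesssim ue^{-u/3+\sigma bu}\phi(z)$.

For the last two classes we split the excursion at some $w_l$ and use the following estimate. Consider inverse branches $\psi$ of positive order that are univalent on $D_{s|w|}(w)$, where $s\le1$. They omit $0$. So the Koebe theorem lets us move $w$ away from $\mathbb R$ by $s|w|/2$, and (4.1) gives
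$$\sum_\psi|\psi'(w)|^2\phi(\psi(w))\lesssim Ms^{-C}\phi(w).\tag{4.2}$$

*4. $\nu\ge1$ and $|w_\nu|\le e^{-bu}|z|$.* Here $|w_\nu|\le|z_n|$. By Lemma 4.1(c), the branch from $w_\nu$ to $z_n$ satisfies (4.2) with $s\asymp1$. Sum the segments from $z$ to $w_\nu$ by Lemma A.3, as in class 2. The total weight is $\lesssim Mue^{-\sigma bu}\phi(z)$.

*5. All other excursions.* Lemma 4.1(a) gives $\nu\le C(1+bu)$. For small $b$, Lemma 4.1(b) then gives $\chi'\ge u/3$, so there is a gate $v$ as in Lemma 4.1(d).

Lemma A.3 applies to the segments from $z$ to $w_1$, with $X$ the union of the discs of radius $Ce^{-u/6}|v|$ about $\xi$ and $\bar\xi$. For a fixed gate, these segments have total weight $\lesssim ue^{-u/3}|v|^\sigma|z|^{-2}$.

Moreover,
$$\prod_{l=1}^\nu\Delta_l\le2^\nu\,\frac{|w_1|^2}{\min(|w_\nu|,|z_n|)^2}\lesssim e^{Cbu}.$$
Composing the branches in Lemma 4.1(c), we see that the branch from $w_1$ to $z_n$ satisfies (4.2) with $s\gtrsim e^{-Cbu}$. Now sum over the gates with $|v|\lesssim|z|$, using Lemma 3.3(i). The total weight is $\lesssim Mue^{-u/3+Cbu}\phi(z)$.

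For small $b$, all five bounds decay exponentially in $u$. ∎

### 4.3. Proof of Theorem 2.2

By Proposition 4.2, for small $\kappa>0$ and $z\in\Sigma\cap\overline{D_4}$,
$$\sum_\gamma\mu(\gamma)\big(e^{\kappa\chi(\gamma)}-1\big)\le CM\kappa\,\phi(z).\tag{4.3}$$
We now argue as in Khasminskii's lemma on exponential moments. Put
$$H_N(z)=\sum_{n\le N}\sum_{w\in f^{-n}(z)}|(f^n)'(w)|^{-2}e^{\kappa\chi_n(w)}\phi(w),\qquad a_N=\sup_{\Sigma\cap\overline{D_4}}\frac{H_N}{\phi}.$$
Note that $a_0=1$, and that preimages of $\overline{D_4}$ stay in $\overline{D_4}$.

Cut a backward orbit at its visits to $\Sigma$ into excursions $\gamma_1,\gamma_2,\dots$. Its cost $\chi$ satisfies
$$e^{\kappa\chi}=1+\sum_i\big(e^{\kappa\chi(\gamma_i)}-1\big)\,e^{\kappa\sum_{l>i}\chi(\gamma_l)} .$$
Sum first over the part after $\gamma_i$, then over $\gamma_i$ using (4.3), and then over the part before $\gamma_i$. This gives
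$$H_N(z)\le G_\sigma(z)\,(1+CM\kappa\,a_{N-1}).$$
By (4.1), $a_N\le CM(1+CM\kappa\,a_{N-1})$. If $\kappa$ is a small multiple of $M^{-2}$, the sequence $a_N$ is bounded.

Take $z=4i$, and let the following sums run over all its iterated preimages. By the formula for $\chi_n$ we have shown that
$$\sum|(f^n)'(w)|^{-2+\kappa}|\operatorname{Im}w|^{\kappa}<\infty .$$
Since the preimages of $D_1(4i)$ are disjoint, we also have
$$\sum|(f^n)'(w)|^{-2}|\operatorname{Im}w|^{-\kappa}\lesssim\int_{D_5}|\operatorname{Im}w|^{-\kappa}<\infty .$$
The Cauchy–Schwarz inequality proves the first claim with $\delta=\kappa/2$.

Every $w\in D_3\setminus J_c$ has a first iterate $f^n(w)$ in the annulus $\{3\le|\zeta|\le11\}$. The inverse branches have bounded distortion on the upper and lower halves of this annulus. The Koebe theorem gives $\operatorname{dist}(w,J_c)\gtrsim|(f^n)'(w)|^{-1}$. Hence the set $\{0<\operatorname{dist}(\cdot,J_c)<r\}$ has area at most
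$$C\sum_{|(f^n)'(w)|^{-1}\le Cr}|(f^n)'(w)|^{-2}=O(r^\delta),$$
where the sum is again over preimages of $4i$. If $J_c$ has zero area, this gives $\overline{\dim}_BJ_c\le2-\delta$. ∎

## 5. The area estimate

In this section $s\in\{1/2,1\}$.

### 5.1. Scales in a gap of the nest

**Lemma 5.1.** *Let $r\le R/100$, and suppose that every critical pullback of $(-2R,2R)$ has length at most $r^2/100$. Let $X_r$ be the set of points whose orbits meet $D_r$. Then both $r^2G_s(ir)$ and $\int_{X_r}\phi_s$ are at most $C(r^s+r^2G_s(iR))$.*

*Proof.* Consider an orbit $w_0,w_1,\dots$ and a visit $w_n\in D_r$. Call the visit *primary* if $D_{2R}$ pulls back univalently along $w_0,\dots,w_n$.

If the visit is not primary, let $n'<n$ be the largest time at which the pullback contains $0$. The pullback at time $n'+1$ is univalent and contains $c$, so it is symmetric about $\mathbb R$. By Lemma A.1 and the hypothesis, $|w_{n'}|\le r/10$.

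For $n'<l<n$, the inverse branch $\psi$ that gives $w_l$ is real and omits $0$. The Koebe theorem gives $|w_l/\psi(0)-1|\le0.03$, so $w_l$ is close to the real axis in argument. Thus none of $w_{n'},\dots,w_{n-1}$ lies in $Q=D_{r/10}(ir/2)$.

Start from a visit to $Q$ at time $n$, and repeat the passage from $n$ to $n'$. We arrive at a primary visit at some time $n_0\le n$, and there is no visit to $Q$ during $[n_0,n)$. So distinct visits to $Q$ give distinct primary visits. Also, the first visit of an orbit to $D_r$ is primary.

Integrating against $\phi_s$, we find that both $\int_QG_s$ and $\int_{X_r}\phi_s$ are at most
$$\sum_\psi\int_{D_r}|\psi'|^2\,\phi_s\circ\psi ,$$
where $\psi$ runs over the univalent inverse branches on $D_{2R}$. The identity contributes $Cr^s$. Every other branch omits $0$ and contributes $\lesssim r^2|\psi'(iR)|^2\phi_s(\psi(iR))$. Finally, $r^2G_s(ir)\lesssim\int_QG_s$ by (2.1). ∎

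Fix a large absolute constant $K\ge100$ and put $y_j=K^{-j}$. Call $j\ge1$ *bad* if $[y_{j+2},y_{j-1}]$ meets $\mathcal R$, and *good* otherwise.

Let $j$ be good. Since $\alpha_n\asymp\beta_n$, there is a nice interval $T$ with $t>y_{j-1}$ and $t'<y_{j+2}$. By Lemma 3.2(b), Lemma 5.1 applies with $R=y_j$ and $r=y_{j+1}$. Put $u_j=y_j^{2-s}G_s(iy_j)$. For large $K$ we obtain
$$u_{j+1}\le C+\tfrac12u_j\quad(j\text{ good}),\qquad u_{j+1}\le K^7u_j\quad(j\text{ bad}),\tag{5.1}$$
where the second inequality follows from (2.1).

### 5.2. Counting bad scales

**Lemma 5.2.** *For every $\theta>0$ there is $\Lambda>1$ such that, under (1.1), any $\ell$ consecutive indices include at most $\theta\ell+C(\theta,B)$ bad ones.*

*Proof.* Let $L$ be large, and consider a cascade. Suppose that $t_{i+1}\ge t_i/L$ for some $1\le i<m$. By Lemma 3.1(b), $\lambda t_{i+1}^2\lesssim t_i$. Hence every radius $t_l$ with $l<m$ satisfies
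$$t_l>|F(0)|\gtrsim1/\lambda\gtrsim t_i/L^2 .$$
So, apart from $t_0$ and $t_m$, the radii of a cascade form a sequence decreasing by factors of at least $L$, followed by a cluster within a total factor $CL^2$.

Suppose that $N$ tops and $N_0$ intervals $P_n$ have radii in the range of scales under consideration. Then the number of bad indices is at most
$$C\big(\ell/\log L+(N+N_0+1)\log L\big).$$
By (R3) and (1.1), for any $\varepsilon>0$,
$$N\le\varepsilon\ell+C(\varepsilon)(N_0+1),\qquad N_0\le1+C\,\frac{\ell+\log B}{\log\Lambda}.$$
Choose $L$, then $\varepsilon$, then $\Lambda$. ∎

### 5.3. Proofs of the main results

*Proof of Theorem 1.2.* Choose $\theta$ with $K^{7\theta}2^{-(1-\theta)}<1$, and take $\Lambda$ from Lemma 5.2. The product of the multipliers in (5.1) over any $\ell$ consecutive indices is then exponentially small in $\ell$, up to a factor depending on $B$. Since $u_1\lesssim1$, the sequence $u_j$ is bounded in terms of $B$. By (2.1), $f$ is $(1/2,M)$-lean with $M=M(B)$.

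It remains to show that $J_c$ has zero area. Apply Lemma 5.1 along a sequence of good indices tending to infinity. It shows that the points whose orbits accumulate at $0$ form a null set.

For almost every other $w\in J_c$, the limit set $\omega(w)$ lies in the postcritical set [Mc94, Theorem 3.9]. It is therefore a real compact invariant set avoiding $0$, and so it is hyperbolic by Mañé's theorem [MvS, Ch. III]. We have
$$|\operatorname{Im}f^{n+1}(w)|=2|\operatorname{Re}f^n(w)|\,|\operatorname{Im}f^n(w)| .$$
By hyperbolicity, these imaginary parts can tend to zero only if some $f^n(w)$ is real. Such points $w$ form a null set.

Theorem 2.2 now completes the proof. ∎

*Proof of Theorem 1.1.* If $p_c$ is at most $N$ times renormalizable and all its cycles are repelling, then (1.1) holds with $B=\Lambda^N$. If $c\notin[-2,1/4]$, or if there is a non-repelling cycle, then $p_c$ is hyperbolic or parabolic, and $\dim_HJ_c<2$ by [Ur, Mc00]. ∎

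*Proof of Corollary 1.3.* Choose $P$ so that essential period at least $P$ implies $\beta_{n+1}/\beta_n\le1/\Lambda$. If this holds for all $n\ge n_0$, then (1.1) holds with $B=\Lambda^{n_0}$. ∎

## Appendix A. Technical statements

**Lemma A.1.** *Suppose that $f^k$ maps an interval $W$ diffeomorphically onto $O$. The inverse extends univalently to $(\mathbb C\setminus\mathbb R)\cup O$. It maps the disc with diameter $O$ into the disc with diameter $W$, and it does not increase hyperbolic lengths.*

*Suppose that intervals $I\subset T$ with $\ell(I|T)=\ell\le1$ are pulled back along an orbit, and that at most one pullback of $T$ of positive order contains $0$. Then the final hyperbolic length is $\lesssim\sqrt\ell$.*

*Proof.* The first part is the Schwarz lemma in the slit plane; see [LY, §2]. For the second part, only the step through $0$ needs attention. Let $(c+e_1,c+e_2)$ be the inner interval before that step, and let $c+t^2$ be the right end of the outer one. Then $e_2-e_1\lesssim\ell(t^2-e_2)$. Considering the cases $e_2\ge t^2/4$ and $e_2<t^2/4$ separately gives
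$$\sqrt{e_2}-\sqrt{\max(e_1,0)}\lesssim\sqrt\ell\,(t-\sqrt{e_2}).\qquad∎$$

**Lemma A.2.** *Let $\psi$ be an inverse branch of $f^n$ on a half-plane. In the hyperbolic metric, $\log(|\operatorname{Im}z|\,|\psi'(z)|)$ is $2$-Lipschitz, while $\log|\psi|$ and $\log|\operatorname{Im}\psi|$ are $1$-Lipschitz. In particular, the cost of $\psi$ is $3$-Lipschitz.*

*If $\psi$ is any real univalent map on a disc centered on $\mathbb R$, then $|\operatorname{Im}\psi(z)|\asymp|\psi'(z)|\,|\operatorname{Im}z|$ on the concentric disc of half the radius.*

*Proof.* The bounds on $\log|\psi|$ and $\log|\operatorname{Im}\psi|$ follow from the Schwarz lemma. The others follow from the Koebe theorem, applied in the last case to the pair $z,\bar z$. ∎

**Lemma A.3.** *Let $z\in\Sigma$, and let $U$ be the hyperbolic disc of radius $1$ about $z$. Let $\Psi$ be a family of inverse branches of iterates of $f$, each of cost at most $u+1$ at $z$, with $\psi(U)\subset X$ for all $\psi\in\Psi$. Then*
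$$\sum_{\psi\in\Psi}|\psi'(z)|^2\phi(\psi(z))\lesssim(1+u)\,|z|^{-2}\int_X\phi .$$

*Proof.* By Lemma A.2, each term is comparable to $|z|^{-2}\int_{\psi(U)}\phi$. Suppose that a point lies in $k$ of the sets $\psi(U)$. The corresponding branches have distinct orders, so the orbit of that point visits $U$ at $k$ distinct times. Each step taken from $U$ has cost $\gtrsim1$. The longest of the branches therefore has cost $\gtrsim k-1$ at some point of $U$. Lemma A.2 gives $k\lesssim1+u$. ∎
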